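\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\title[The stable cohomology of the Morava stabilizer groups]
	{The stable cohomology of the Morava stabilizer groups \\
	and the image-of-$J$ spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55Q45, 55T15, 22E41, 19D55, 14G45}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
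\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\longto}{\longrightarrow}
\renewcommand{\:}{\colon}

\begin{document}

\begin{abstract}
We show that, at every prime~$p$, the continuous cohomology of the
height~$n$ Morava stabilizer group with constant $p$-adic coefficients
agrees in degrees less than~$n$ with the cohomology of the algebraic
$K$-theory space of~$\bZ_p$.  For $p$ odd, that space is the product of
the image-of-$J$ space, its delooping and~$SU$.  This determines a direct
summand of the Adams--Novikov $E_2$-term for the $K(n)$-local sphere, in
a range that grows with the height.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $n\ge2$, and let $D$ be the central division
algebra over~$\bQ_p$ with invariant~$1/n$.  The Morava stabilizer group of
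height~$n$ is the group of units
$$
\bS_n = \cO_D^\times
$$
in its maximal order.  This is a compact $p$-adic Lie group of
dimension~$n^2$.  We shall compare it with the non-compact group
$$
GL_n^\circ = \{ g \in GL_n(\bQ_p) \mid \det(g) \in \bZ_p^\times \} \,.
$$
Let $H_c^*$ denote continuous cohomology, and let $\Lambda = \bZ/p^e$,
for some $e\ge1$, with the trivial action.  Our first result is a
cohomological Jacquet--Langlands correspondence for torsion coefficients.

\begin{theorem} \label{thm:compare}
For $s<n$ there are isomorphisms
$$
H_c^s(\bS_n; \Lambda) \cong H_c^s(GL_n^\circ; \Lambda) \,.
$$
They are compatible with products, with change of~$\Lambda$, and with the
Steenrod operations.
\end{theorem}

The isomorphism comes from a stack that maps to the classifying stacks of
both groups.  It is useful because the groups $GL_n^\circ$ include into one
another as $n$ grows, so that they can be studied by homological stability.
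The groups $\bS_n$ have no such inclusions for consecutive heights.

We apply this to the Adams--Novikov spectral sequence
\begin{equation} \label{eq:anss}
E_2^{s,t} = H_c^s(\bG_n; \pi_t E_n)
	\Longrightarrow \pi_{t-s} L_{K(n)} S
\end{equation}
for the $K(n)$-local sphere~\cite{DH04}.  Here $E_n$ is Lubin--Tate theory
over $\bar\bF_p$, and $\bG_n = \bS_n \rtimes \Gal(\bar\bF_p/\bF_p)$.  At
height one the stabilizer group is $\bZ_p^\times$, acting on $K$-theory by
Adams operations, and the connective counterpart of $L_{K(1)} S$ is the
image-of-$J$ spectrum~$j$.  For $p$ odd it is given by the $p$-complete
homotopy fiber sequence
$$
j \longto \ell \overset{\psi}\longto \Sigma^q \ell \,,
$$
where $q = 2p-2$, $\ell$ is the connective Adams summand, and $\psi$
lifts $\psi^r-1$ for a topological generator~$r$ of~$\bZ_p^\times$.
Bruner and Rognes~\cite{BR22} determined the entire Adams spectral
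sequence for~$j$, at all primes.

At greater heights the difficulties begin with the cohomology of~$\bS_n$.
With $\bQ_p$-coefficients it is an exterior algebra on classes in degrees
$1, 3, \dots, 2n-1$, by work of Lazard~\cite{Laz65} and Morava.  The
mod~$p$ cohomology has the same form when $p$ is large compared
with~$n$, by Kang--Salch~\cite{KS24} and Dotto--Le~Hung~\cite{DLH25}.  For
a fixed prime, the calculations known to us treat either small heights or,
as in Ravenel's work~\cite[\S6.3]{Rav86}, cohomological degrees at
most~$2$.  We determine the limit as the height tends to infinity, and
find that it is built from the height one spectrum~$j$.
Let $J$ be the base point component of $\Omega^\infty j$, and
let $BJ = \Omega^\infty \Sigma j$.

\begin{theorem} \label{thm:main}
Let $p$ be any prime.  For $s<n$ there are isomorphisms
$$
H_c^s(\bS_n; \Lambda) \cong H^s(BGL(\bZ_p)^+; \Lambda) \,,
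$$
compatible with products, with change of~$\Lambda$, and with the Steenrod
operations.  In particular, the left hand side is independent of~$n$ in
this range.  For $p$ odd,
$$
H_c^s(\bS_n; \Lambda) \cong H^s(J \times BJ \times SU; \Lambda)
	\qquad\text{for $s<n$.}
$$
\end{theorem}

At $p=2$ the algebraic $K$-theory of~$\bZ_2$ is built from the complex
image-of-$J$ spectrum, its suspension and $\Sigma^3 ku$ by two homotopy
fiber sequences, as shown by Rognes~\cite{Rog99}.

\begin{corollary} \label{cor:E2}
For $s<n$ the group $E_2^{s,0}$ in~\eqref{eq:anss} has a direct summand
isomorphic to
$$
H_c^s(\bS_n; \bZ_p) \cong H^s(BGL(\bZ_p)^+; \bZ_p) \,.
$$
If $p$ is odd and $0 < iq < n$, then this summand of $E_2^{iq,0}$ contains
an element of order $p^{1+\ord_p(i)}$.
\end{corollary}

\begin{remark}
The factor $BJ \times SU$ accounts for the rational cohomology.  The
factor~$J$ is rationally trivial and $(q-2)$-connected, so it is invisible
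in our range when $p$ is large compared with~$n$.  For $p$ odd and
$n \ge 2p-1$, it contributes torsion to $H_c^*(\bS_n; \bZ_p)$.  This
happens also when $p-1$ does not divide~$n$, in which case $\bS_n$ has no
elements of order~$p$.  As $n$ grows, the order of the torsion is unbounded.
\end{remark}

\begin{remark}
Our results stop short of a higher analogue of~\cite{BR22}.  We do not
determine the complementary summand in $E_2^{s,0}$, which the chromatic
vanishing conjecture predicts to be zero, and we do not determine any
differentials in~\eqref{eq:anss}.  Nor do we claim that the range $s<n$ is
optimal.  The rational calculation shows that Theorem~\ref{thm:main} fails
for $s = 2n+1$.
\end{remark}

\begin{remark}
The starting point for Theorem~\ref{thm:compare} is the isomorphism between
the Lubin--Tate and Drinfeld towers.  It was brought into chromatic
homotopy theory by Barthel, Schlank, Stapleton and Weinstein~\cite{BSSW24},
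who used it to calculate $\pi_* L_{K(n)} S$ rationally; see
also~\cite{BMR26}.  The cohomology of Drinfeld's space was calculated by
Schneider--Stuhler~\cite{SS91} for coefficients prime to~$p$, and by
Colmez--Dospinescu--Nizio{\l}~\cite{CDN21} for $p$-torsion coefficients.
The latter calculation suggests our Proposition~\ref{prop:remove}.  We give
a direct proof, using the tubes of~\cite{SS91} and Orlik's fundamental
complex~\cite{Orl05}.  The stability arguments adapt methods of
Suslin~\cite{Sus84} and Quillen~\cite{Qui76} to continuous cohomology.
\end{remark}

In Section~\ref{sec:towers} we recall the two towers, and in
Section~\ref{sec:hyperplanes} we prove Theorem~\ref{thm:compare}.
Section~\ref{sec:stability} establishes stability for the
groups~$GL_n^\circ$.  In Section~\ref{sec:imJ} we identify the stable
value, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:E2}.

\section{The two towers} \label{sec:towers}

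Cohomology has coefficients in~$\bF_p$ unless others are shown.  We often
pass from $\bF_p$ to~$\Lambda$ by the following observation.  A map of
cochain complexes is bijective on cohomology in degrees $s<n$, and
injective in degree~$n$, precisely when its homotopy fiber has no
cohomology in degrees $s \le n$.  The latter condition is preserved by
extensions of coefficients.

Let $C$ be the completed algebraic closure of~$\bQ_p$, and fix a compatible
system of $p$-power roots of unity in~$C$.  Rigid spaces over~$C$ are
viewed as adic spaces.  We regard them, and also locally profinite sets, as
sheaves on the $v$-site of perfectoid spaces over~$C$.  If a $p$-adic Lie
group~$\Gamma$ acts on such a sheaf~$W$, we write $[W/\Gamma]$ for the
quotient stack and $H^*([W/\Gamma]; \Lambda)$ for its $v$-cohomology.  The
quotient of a point is denoted~$B\Gamma$.

\begin{proposition}[{\cite[Props.~14.7--14.9, Lem.~15.6]{Sch17}}]
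\label{prop:qc}
Let $W$ be a quasi-compact separated rigid space and let $S$ be a profinite
set.  Then $H^b(W \times S; \Lambda)$ is the group of locally constant
functions from~$S$ to the {\'e}tale cohomology group $H^b(W; \Lambda)$.
\end{proposition}

For such~$W$, the {\v C}ech nerve of $W \to [W/\Gamma]$ therefore gives a
spectral sequence
\begin{equation} \label{eq:HS}
H_c^a(\Gamma; H^b(W; \Lambda)) \Longrightarrow H^{a+b}([W/\Gamma]; \Lambda) \,.
\end{equation}
In particular, $H^*(B\Gamma; \Lambda) = H_c^*(\Gamma; \Lambda)$.

Let $\bP$ be the projective space of lines in~$C^n$.  A continuous
homomorphism $\Gamma \to GL_n(C)$ makes $\cO(1)$ a line bundle on
$[\bP/\Gamma]$, and the Kummer sequence gives its Chern class
$y \in H^2([\bP/\Gamma]; \Lambda)$.

\begin{lemma} \label{lem:proj}
$H^*([\bP/\Gamma]; \Lambda)$ is a free $H_c^*(\Gamma; \Lambda)$-module on
$1, y, \dots, y^{n-1}$.  Hence
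$$
H_c^*(\Gamma; \Lambda) \longto H^*([\bP/\Gamma]; \Lambda)/(y)
$$
is an isomorphism in degrees less than~$2n$.
\end{lemma}

\begin{proof}
The {\'e}tale cohomology of~$\bP$ agrees with that of the algebraic
projective space \cite[Thm.~3.7.2]{Hub96}, so it is $\Lambda[y]/(y^n)$.
These classes extend over $[\bP/\Gamma]$, and the multiplicative spectral
sequence~\eqref{eq:HS} collapses.
\end{proof}

For a point $x \in \bP$, let $V_x$ be the space of $\bQ_p$-rational linear
forms that vanish at~$x$.  Drinfeld's space is the open subspace
$$
\Omega = \{ x \in \bP \mid V_x = 0 \} \,,
$$
which is stable under $GL_n(\bQ_p)$.  The group $\bS_n$ also acts linearly
on~$\bP$, by way of an isomorphism $D \otimes_{\bQ_p} C \cong M_n(C)$.

\begin{proposition}[\cite{Fal02}, \cite{FGL08}, {\cite[\S\S6--7]{SW13}}]
\label{prop:towers}
There is a perfectoid space~$\cM$ over~$C$, with commuting actions of
$GL_n^\circ$ and~$\bS_n$, and there are maps
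$$
\bP \overset{\pi_{GH}}\longleftarrow \cM \overset{\pi_{HT}}\longto \Omega
$$
with the following properties.
\begin{enumerate}
\item
$\pi_{GH}$ is an $\bS_n$-equivariant pro-{\'e}tale $GL_n^\circ$-torsor.
\item
$\pi_{HT}$ is a $GL_n^\circ$-equivariant pro-{\'e}tale $\bS_n$-torsor.
\item
The line bundles $\pi_{GH}^* \cO(1)$ and $\pi_{HT}^* \cO(-1)$ are
equivariantly isomorphic.
\end{enumerate}
\end{proposition}

These are the Gross--Hopkins and Hodge--Tate period maps.  The full
Lubin--Tate space at infinite level is a torsor for $GL_n(\bQ_p)$ over~$\bP$
and for $D^\times$ over~$\Omega$.  Our space~$\cM$ is the part where the
quasi-isogeny has height zero, and this part has stabilizer $GL_n^\circ$ in
the first group and $\bS_n$ in the second.  The first line bundle in~(3) is
the Lie algebra of the universal formal group.  By the Hodge--Tate sequence
the second is its Tate twist, which our choice of roots of unity
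identifies with it.

Passing to the quotient by both groups, we obtain a stack
\begin{equation} \label{eq:Y}
\cY = [\bP/\bS_n] \cong [\Omega/GL_n^\circ] \,,
\end{equation}
on which the two classes called~$y$ agree up to sign.

\section{Removing the rational hyperplanes} \label{sec:hyperplanes}

We now show that the inclusion $[\Omega/GL_n^\circ] \subset
[\bP/GL_n^\circ]$ does not change the cohomology in low degrees.  Each
rational hyperplane has codimension one in~$\bP$, but the hyperplanes vary
in a $p$-adic manifold of dimension~$n-1$, and this delays their
contribution by $n-1$ degrees.

For $x \in \bP$ with homogeneous coordinates~$x_i$, let
$|x| = \max_i |x_i|$.  Let $V$ be a space of rational linear forms, of
dimension~$d$ with $0<d<n$, and let $V^\circ \subset V$ be the lattice of
forms with coefficients in~$\bZ_p$.  For $m\ge0$ let
$$
T_m(V) = \{ x \in \bP \mid
	\text{$|\lambda(x)| < |p|^m |x|$ for all $\lambda \in V^\circ$} \} \,.
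$$
This is a closed subset of the adic space~$\bP$, and it only depends on
$V^\circ$ modulo~$p^{m+1}$.  Its complement $W_m(V)$ is quasi-compact.
These tubes decrease with~$m$, and their intersection is
$\{x \mid V \subset V_x\}$.  Let $Q_m^*(V)$ be the cokernel of the
restriction $H^*(\bP) \to H^*(W_m(V))$.

\begin{lemma} \label{lem:discs}
The kernel of $H^*(\bP) \to H^*(W_m(V))$ is spanned by the classes $y^i$
with $d \le i < n$.  The restriction $Q_{m+3}^*(V) \to Q_m^*(V)$ is zero.
\end{lemma}

\begin{proof}
After acting by $GL_n(\bZ_p)$ we may assume that $V$ is spanned by the
first $d$ coordinates.  Then
$$
W_m(V) = \{ x \mid \text{$|x_i| \le |p|^{-m} \max(|x_1|, \dots, |x_d|)$
	for $i>d$} \}
$$
is a bundle of closed polydiscs over~$\bP^{d-1}$, with a zero section.  The
line bundle $\cO(1)$ is pulled back from the base.  This proves the first
claim, and shows that the image of $H^*(\bP)$ equals that of
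$H^*(\bP^{d-1})$.

For the second claim, consider a bundle $\pi \: B \to Y$ of closed
one-dimensional discs, and the subbundle $\pi' \: B' \to Y$ obtained by
multiplying the radius by~$|p|^3$.  By \cite[Prop.~2.6.1]{Hub96}, the stalk
of $R^b \pi_* \bF_p$ at a geometric point $\Spa(C', C'^+)$ is the
cohomology of the fiber.  This is an affinoid with ring of functions
$C'\langle z \rangle$, and its cohomology does not depend on~$C'^+$, by
\cite[\S3.2]{Hub96}.  The cohomology of a closed disc vanishes for $b\ge2$,
by \cite[\S6.1]{Ber93}.  It is $\bF_p$ for $b=0$, and it is
$C'\langle z \rangle^\times \otimes \bF_p$ for $b=1$, by Kummer theory.

A unit in $C'\langle z \rangle$ has the form $a(1+f)$, where $a$ is
constant, $f(0)=0$ and $|f|<1$.  On the smaller disc we have
$|f| \le |p|^3 < |p|^{p/(p-1)}$, so that the unit becomes a $p$-th power.
Hence $R^1 \pi_* \bF_p \to R^1 \pi'_* \bF_p$ is zero.  By the Leray spectral
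sequence, the image of $H^*(B) \to H^*(B')$ is contained in that
of~$H^*(Y)$.  Applying this to the coordinates $x_n, \dots, x_{d+1}$ in
turn, we find that the image of $H^*(W_{m+3}(V))$ in $H^*(W_m(V))$ comes
from~$H^*(\bP^{d-1})$.
\end{proof}

For a nonempty subset $I = \{d_1 < \dots < d_k\}$ of $\{1, \dots, n-1\}$,
let $F_I$ be the compact $p$-adic manifold of flags
$V_1 \subset \dots \subset V_k$ of spaces of rational linear forms, with
$\dim V_i = d_i$.  It maps onto a Grassmannian, so
\begin{equation} \label{eq:dim}
\dim F_I \ge d_k (n-d_k) \ge n-1 \,.
\end{equation}
Let $F_{I,m}$ be the finite set of reductions modulo~$p^{m+1}$ of the flags
$V_1^\circ \subset \dots \subset V_k^\circ$.  Then $F_I = \lim_m F_{I,m}$.
Recall that a tower of groups is \emph{pro-zero} if each term receives the
zero map from some later term.

\begin{lemma} \label{lem:duality}
Let $U$ be an open subgroup of $1 + p^2 M_n(\bZ_p)$.  For $a < \dim F_I$
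the tower $\{ H_c^a(U; \bF_p[F_{I,m}]) \}_m$ is pro-zero.
\end{lemma}

\begin{proof}
By Lazard~\cite{Laz65} and Serre~\cite{Ser65}, a torsion-free $p$-adic
analytic pro-$p$ group is a Poincar{\'e} duality group, with cohomological
dimension equal to its dimension as a manifold.  This applies to $U$ and to
its closed subgroups.  The terms in the tower are therefore finite, and the
colimit of their duals is $H_c^{n^2-a}(U; C(F_I))$, where $C(F_I)$ denotes
the locally constant functions on~$F_I$.  The group $U$ has finitely many
orbits in~$F_I$, all open, and the stabilizers have dimension
$n^2 - \dim F_I$.  By Shapiro's lemma the colimit vanishes for
$a < \dim F_I$.
\end{proof}

\begin{proposition} \label{prop:remove}
The restriction
$$
H^s([\bP/GL_n^\circ]; \Lambda) \longto H^s([\Omega/GL_n^\circ]; \Lambda)
$$
is bijective for $s<n$ and injective for $s=n$.
\end{proposition}

\begin{proof}
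We may take $\Lambda = \bF_p$.  Let $U_0 = 1 + p^2 M_n(\bZ_p)$.  Each term
in the {\v C}ech nerve of $[\bP/U_0] \to [\bP/GL_n^\circ]$ is a disjoint
union of stacks $[\bP/U]$, with $U$ open in~$U_0$, and likewise
for~$\Omega$.  It therefore suffices to show, for each such~$U$, that the
homotopy fiber of the restriction from $[\bP/U]$ to $[\Omega/U]$ has no
cohomology in degrees $s \le n$.

For a closed subset~$T$, let $\bF_{p,T}$ be the cokernel of the map to
$\bF_p$ from the constant sheaf on the complement of~$T$, extended by zero.
With $Z = \bP \setminus \Omega$, we must prove that
\begin{equation} \label{eq:goal}
\Ext^s(\bF_{p,Z}, \bF_p) = 0 \qquad\text{for $s \le n$,}
\end{equation}
where $\Ext$ is formed in sheaves of $\bF_p$-vector spaces on~$[\bP/U]$.

Let $T_{I,m} \subset \bP \times F_{I,m}$ be the $U$-stable closed subset of
pairs $(x, V_\bullet)$ with $x \in T_m(V_k)$.  Let $\cF_{I,m}$ be the direct
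image of $\bF_{p,T_{I,m}}$ along the finite {\'e}tale map
$$
[(\bP \times F_{I,m})/U] \longto [\bP/U] \,,
$$
and let $\cF_I = \colim_m \cF_{I,m}$.  The alternating sums of the maps
induced by omitting a member of a flag define a complex
\begin{equation} \label{eq:orlik}
0 \to \bF_{p,Z} \longto \bigoplus_{|I|=1} \cF_I
	\longto \bigoplus_{|I|=2} \cF_I \longto \cdots
	\longto \bigoplus_{|I|=n-1} \cF_I \to 0 \,.
\end{equation}
We claim that it is exact.  This can be checked after pullback to~$\bP$,
where all of the sheaves come from the underlying topological space.  The
stalk of $\cF_I$ at~$x$ consists of the locally constant functions on the
space of flags in~$F_I$ with $V_k \subset V_x$.  For $x \in \Omega$ all of
the stalks vanish.  For $x \in Z$ we get the augmented complex of locally
constant cochains on the poset of nonzero subspaces of~$V_x$.  Adjoining
the largest element~$V_x$ to each flag gives a contraction of this complex,
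which proves the claim.

Next we show that
\begin{equation} \label{eq:vanish}
\Ext^s(\cF_I, \bF_p) = 0 \qquad\text{for $s < 2 d_k + \dim F_I$.}
\end{equation}
Let $M_m^b$ be the $b$-th cohomology group of $\bP \times F_{I,m}$ with
supports in~$T_{I,m}$.  Both this space and the complement of $T_{I,m}$ are
quasi-compact, so Proposition~\ref{prop:qc} gives a tower of spectral
sequences
$$
H_c^a(U; M_m^b) \Longrightarrow \Ext^{a+b}(\cF_{I,m}, \bF_p) \,.
$$
By the first part of Lemma~\ref{lem:discs}, forgetting the supports gives
short exact sequences of $U$-modules
$$
0 \to \bigoplus_{V_\bullet \in F_{I,m}} Q_m^{b-1}(V_k) \longto M_m^b
	\longto N^b \otimes \bF_p[F_{I,m}] \to 0 \,,
$$
where $N^* \subset H^*(\bP)$ is spanned by the $y^i$ with $i \ge d_k$.  By
the second part of that lemma, the tower on the left is pro-zero.  The maps
in the tower on the right are induced by the projections
$F_{I,m+1} \to F_{I,m}$, and $N^b = 0$ for $b < 2 d_k$.  By
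Lemma~\ref{lem:duality}, the tower $\{H_c^a(U; M_m^b)\}_m$ is thus pro-zero
whenever $b < 2 d_k$ or $a < \dim F_I$.  It follows that
$\{\Ext^s(\cF_{I,m}, \bF_p)\}_m$ is pro-zero for $s < 2 d_k + \dim F_I$, and
the Milnor sequence gives~\eqref{eq:vanish}.

By~\eqref{eq:orlik}, the group $\Ext^s(\bF_{p,Z}, \bF_p)$ has a finite
filtration by subquotients of the groups $\Ext^{s+k-1}(\cF_I, \bF_p)$, where
$k = |I|$.  Since $d_k \ge k$, the estimate~\eqref{eq:dim} shows that
$$
s+k-1 < 2k + n - 1 \le 2 d_k + \dim F_I
$$
for $s \le n$.  Hence~\eqref{eq:vanish} implies~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Consider the ring homomorphisms
$$
H_c^*(GL_n^\circ; \Lambda) \longto H^*([\bP/GL_n^\circ]; \Lambda)/(y)
	\longto H^*(\cY; \Lambda)/(y)
	\longleftarrow H_c^*(\bS_n; \Lambda) \,,
$$
obtained from~\eqref{eq:Y}.  The ideal $(y)$ in $H^*(\cY; \Lambda)$ is the
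same for the two descriptions of~$\cY$.  The outer maps are isomorphisms in
degrees less than~$2n$, by Lemma~\ref{lem:proj}.  The middle map is an
isomorphism in degrees less than~$n$, by Proposition~\ref{prop:remove}.

All three are induced by maps of stacks, and are natural in~$\Lambda$.  The
class $y$ lifts compatibly to all coefficient rings~$\bZ/p^e$, so the ideal
it generates is stable under the Bockstein and the other Steenrod
operations.  This gives the asserted compatibilities.
\end{proof}

\section{Stability for the groups $GL_n^\circ$} \label{sec:stability}

In this section we allow $n=1$.  The proof below is Suslin's argument for
general linear groups over infinite fields~\cite{Sus84}, carried out with
sheaves so as to keep track of the topology.

\begin{lemma} \label{lem:unip}
Let a $p$-adic Lie group $\Gamma$ act linearly on $N = \bQ_p^k$.  Then the
restriction $H_c^*(N \rtimes \Gamma) \to H_c^*(\Gamma)$ is an isomorphism.
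\end{lemma}

\begin{proof}
The group $N$ is the union of the open subgroups $p^{-i} \bZ_p^k$, and each
restriction from one of these to the previous one is zero in positive
cohomological degrees.  Hence $H^*(S \times BN) = H^*(S)$ for every profinite
set~$S$.  The claim follows by descent along the map from a point
to~$B\Gamma$.
\end{proof}

\begin{proposition} \label{prop:stability}
For $n\ge1$ the restriction
$$
H_c^s(GL_{n+1}^\circ; \Lambda) \longto H_c^s(GL_n^\circ; \Lambda)
$$
is bijective for $s<n$ and injective for $s=n$.
\end{proposition}

\begin{proof}
We may take $\Lambda = \bF_p$.  For $0 \le k \le n$ let $X_k(n)$ be the
locally profinite set of linearly independent $k$-tuples in~$\bQ_p^n$.  The
free sheaves $\bF_p[X_k(n)]$ form a chain complex on $BGL_n^\circ$, with the
usual alternating sum as differential.

This complex is exact in degrees $k<n$.  Indeed, a cycle is locally a
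finite linear combination of continuous families of $k$-tuples.  At any
given point of the parameter space, we can choose a vector lying outside the
spans of these finitely many tuples.  It remains outside them in a
neighborhood of that point, and over this neighborhood the cone on the cycle
is a chain that it bounds.

We obtain a spectral sequence
$$
E_1^{k,b}(n) = H^b([X_k(n)/GL_n^\circ])
$$
whose abutment vanishes in total degrees $k+b<n$.  For $k<n$ the action on
$X_k(n)$ is transitive, with stabilizer
$\bQ_p^{k(n-k)} \rtimes GL_{n-k}^\circ$.  Hence
$E_1^{k,b}(n) = H_c^b(GL_{n-k}^\circ)$ by Lemma~\ref{lem:unip}.  For $k=n$
the quotient is the discrete set~$\bZ$, by way of the valuation of the
determinant.

For $n\ge2$ the differential $E_1^{0,b}(n) \to E_1^{1,b}(n)$ is the
restriction to~$GL_{n-1}^\circ$.  The differential
$E_1^{1,b}(n) \to E_1^{2,b}(n)$ is zero.  For $n\ge3$ this is because the two
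face maps differ by a transposition matrix that commutes with
$GL_{n-2}^\circ$.  For $n=2$ the target vanishes unless $b=0$, and then both
face maps are the inclusion of the constant functions.

We claim that $d_r = 0$ for all $r\ge2$.  This is clear for $n=1$.  For
$n=2$ the only possible differential has source $E_2^{0,1}(2)$, the kernel of
$H_c^1(GL_2^\circ) \to H_c^1(GL_1^\circ)$, and this is zero because
$SL_2(\bQ_p)$ is perfect.

For $n\ge3$ write $\bQ_p^n = \bQ_p^{n-2} \oplus \bQ_p\{u, v\}$.  The chain
$$
(u, v) - (u, u+v) + (v, u+v)
$$
is a cycle, so concatenation with it defines a $GL_{n-2}^\circ$-equivariant
chain map $\bF_p[X_k(n-2)] \to \bF_p[X_{k+2}(n)]$.  It induces a map of
spectral sequences
$$
\phi \: E_r^{k+2,b}(n) \longto E_r^{k,b}(n-2) \,.
$$
Each of the three pairs induces an isomorphism of $E_1$-terms for $k\ge0$,
by the description above.  These three isomorphisms are equal, since the
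pairs are related by elements of $GL_2(\bZ)$, which lie in $GL_n^\circ$ and
commute with $GL_{n-2}^\circ$.  Hence $\phi$ is an isomorphism for $r=1$ and
$k\ge0$.  The same holds for $r=2$, because the $d_1$-differential entering
$E_1^{2,b}(n)$ is zero.  For $r\ge2$ the target of any $d_r$ lies in a column
where $\phi$ is injective, as long as the earlier differentials vanish.  The
claim follows by induction on $n$ and~$r$.

Consequently $E_2^{0,b}(n) = 0$ for $b<n$, and $E_2^{1,b}(n) = 0$ for
$b<n-1$.  For $n\ge2$ these groups are the kernel and the cokernel of
$H_c^b(GL_n^\circ) \to H_c^b(GL_{n-1}^\circ)$.  Replacing $n$ by $n+1$ gives
the proposition.
\end{proof}

\section{The image-of-$J$ spectrum} \label{sec:imJ}

It remains to identify the limit of the groups $H_c^*(GL_n^\circ)$.  We
first pass from $GL_n^\circ$ to $GL_n(\bZ_p)$, by a continuous version of the
localization theorem in algebraic $K$-theory.

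By a lattice we mean a finitely generated free $\bZ_p$-module.  For a
compact $p$-adic Lie group~$\Gamma$, the groups $H_c^b(\Gamma)$ are finite,
and we write $H_*(\Gamma)$ for their duals.  These satisfy the K{\"u}nneth
theorem.  A map of towers is a \emph{pro-isomorphism} if its kernel and
cokernel are pro-zero.  For towers of finite vector spaces this holds if and
only if the dual map induces an isomorphism of colimits.

Fix a lattice~$L$, and let $\Aff_m$ be the group of automorphisms of
$\bZ_p^m \oplus L$ that commute with the projection to~$L$.  The following
lemma and its proof are due to Quillen~\cite{Qui76} in the discrete case.

\begin{lemma} \label{lem:affine}
Let $\Gamma$ be a compact $p$-adic Lie group acting on~$L$.  The inclusions
$$
GL_m(\bZ_p) \times \Gamma \longto \Aff_m \rtimes \Gamma
$$
induce an isomorphism on $\colim_m H_*$.
\end{lemma}

\begin{proof}
By the Hochschild--Serre spectral sequence we may assume that $\Gamma$ is
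trivial.  The fiber product of lattices over~$L$ makes
$B = \colim_m H_*(\Aff_m)$ a connected Hopf algebra.  Let $\sigma$ be the
endomorphism of~$B$ induced by the retraction
$\Aff_m \to GL_m(\bZ_p) \subset \Aff_m$.  For an extension
$0 \to N \to E \to L \to 0$ there is a natural isomorphism
$$
E \times_L E \cong N \oplus E = (N \oplus L) \times_L E
$$
over~$L$, given by $(x, x') \mapsto (x-x', x')$.  Hence
$\mathrm{id} * \mathrm{id} = \sigma * \mathrm{id}$, where $*$ denotes
convolution.  The identity is invertible under convolution, so
$\sigma = \mathrm{id}$.
\end{proof}

For $1 \le k \le n$ let $P_{k,n} \subset GL_n(\bZ_p)$ be the stabilizer of
the sublattice $p\bZ_p^k \oplus \bZ_p^{n-k}$.  It acts on the quotient
$\bF_p^k$, and we define $\Gamma_{k,n}$ by the extension
$$
1 \to \Gamma_{k,n} \longto P_{k,n} \longto GL_k(\bF_p) \to 1 \,.
$$
Note that $GL_{n-k}(\bZ_p) \subset \Gamma_{k,n}$.

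\begin{lemma} \label{lem:congruence}
For fixed $k$ and~$b$, the restrictions
$H_c^b(\Gamma_{k,n}) \to H_c^b(GL_{n-k}(\bZ_p))$ form a pro-isomorphism as
$n \to \infty$.
\end{lemma}

\begin{proof}
Let $A = \colim_n H_*(\Gamma_{k,n})$.  We must show that the homomorphism
$$
\iota \: \colim_n H_*(GL_n(\bZ_p)) \longto A
$$
is bijective.  It is injective, since its composite with the map induced by
the inclusions $\Gamma_{k,n} \subset GL_n(\bZ_p)$ is the identity.

Any two surjections $\bZ_p^n \to \bF_p^k$ differ by an automorphism of the
source.  Hence a lattice~$E$ with an action of a compact $p$-adic Lie
group~$\Gamma$, together with a $\Gamma$-invariant surjection
$f \: E \to \bF_p^k$, determines a homomorphism
$$
[E,f] \: H_*(\Gamma) \longto A \,.
$$
It does not change if we add to~$E$ a summand on which $\Gamma$ acts
trivially and $f$ vanishes.  If $0 \to N \to E \to L \to 0$ is an exact
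sequence of $\Gamma$-lattices, and $f$ factors through~$L$, then
\begin{equation} \label{eq:additive}
[E, f] = [N \oplus L, f] \,.
\end{equation}
To see this, choose a non-equivariant splitting.  The two actions are given
by homomorphisms $\Gamma \to \Aff_m \rtimes \Gamma$, where $m$ is the rank
of~$N$, and they have the same composite with the retraction to
$GL_m(\bZ_p) \times \Gamma$.  By Lemma~\ref{lem:affine} they agree on
homology after increasing~$m$.

Now let $\Gamma = \Gamma_{k,n}$, with its defining action on $L = \bZ_p^n$
and its invariant surjection $f \: L \to \bF_p^k$.  Let $L_1 = \bZ_p^k$, with
the trivial action and the reduction map $f_1 \: L_1 \to \bF_p^k$.  The fiber
product of $L$ and $L_1$ over $\bF_p^k$ is an extension of $L$ by
$\ker(f_1)$, and also an extension of $L_1$ by $\ker(f)$.  Two applications
of~\eqref{eq:additive} give
$$
[L, f] = [\ker(f_1) \oplus L, f] = [\ker(f) \oplus L_1, f_1] \,.
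$$
The left hand side is the canonical map $H_*(\Gamma_{k,n}) \to A$, and the
right hand side factors through~$\iota$.  Hence $\iota$ is surjective.
\end{proof}

\begin{proposition} \label{prop:localization}
For each~$b$, the restrictions $H_c^b(GL_n^\circ) \to H_c^b(GL_n(\bZ_p))$
form a pro-isomorphism as $n \to \infty$.
\end{proposition}

\begin{proof}
The poset of lattices of rank~$n$ in~$\bQ_p^n$ is directed, hence
contractible.  Filter its simplicial chain complex by the length of $L/L'$,
where $L$ and $L'$ are the largest and the smallest vertex of a simplex.  For
$L' \ne L$, the contribution of the pair $(L, L')$ to the associated graded
is the reduced chain complex of the poset of proper nonzero submodules of
$T = L/L'$, shifted up by two degrees.

If $pT \ne 0$, then this poset is contractible, by the comparisons
$M \subset M + pT \supset pT$.  If $T \cong \bF_p^k$, then the
Solomon--Tits theorem shows that the contribution has homology only in
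degree~$k$, where it is the Steinberg module~$\St_k$ of $GL_k(\bF_p)$.  We
obtain a resolution
$$
0 \to C_n \longto \cdots \longto C_1 \longto C_0 \longto \bF_p \to 0
$$
by smooth $GL_n^\circ$-modules, where $C_k$ is the sum of one copy of $\St_k$
for each pair with $L/L' \cong \bF_p^k$.  Here $\St_0 = \St_1 = \bF_p$, and
the map $C_1 \to C_0$ takes $(L, L')$ to $L' - L$.  These resolutions are
compatible with the stabilization $L \mapsto L \oplus \bZ_p$.

For each~$k$, the orbits of $GL_n^\circ$ on such pairs are indexed by the
integers~$i$.  They are represented by $L_i = p^i \bZ_p \oplus \bZ_p^{n-1}$,
with the sublattice obtained by multiplying the first $k$ coordinates
by~$p$.  Conjugation by a diagonal matrix identifies the stabilizer with
$P_{k,n}$, compatibly with stabilization, where we set
$P_{0,n} = GL_n(\bZ_p)$.  By Shapiro's lemma we get a tower of spectral
sequences
$$
E_1^{k,b} = \prod_{i \in \bZ} H_c^b(P_{k,n}; \St_k^*)
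	\Longrightarrow H_c^{k+b}(GL_n^\circ) \,.
$$

The Steinberg module is projective over $\bF_p[GL_k(\bF_p)]$, so
$$
H_c^b(P_{k,n}; \St_k^*) =
	(H_c^b(\Gamma_{k,n}) \otimes \St_k^*)^{GL_k(\bF_p)}
$$
for $k\ge1$.  The subgroup $GL_k(\bZ_p) \subset P_{k,n}$ surjects onto
$GL_k(\bF_p)$ and commutes with $GL_{n-k}(\bZ_p)$.  By
Lemma~\ref{lem:congruence}, the displayed tower is therefore pro-isomorphic to
$$
H_c^b(GL_{n-k}(\bZ_p)) \otimes (\St_k^*)^{GL_k(\bF_p)} \,.
$$
This is zero for $k\ge2$, since $\St_k$ is then irreducible and nontrivial.
As the same tower occurs for every~$i$, it follows that $E_1^{k,b}$ is
pro-zero for $k\ge2$.

For $k=0$ and $k=1$, restriction to $GL_{n-1}(\bZ_p)$ gives a
pro-isomorphism from $d_1 \: E_1^{0,b} \to E_1^{1,b}$ to the map
$$
\prod_{i \in \bZ} H_c^b(GL_{n-1}(\bZ_p)) \longto
	\prod_{i \in \bZ} H_c^b(GL_{n-1}(\bZ_p))
$$
taking $(x_i)_i$ to $(x_{i+1} - x_i)_i$.  This map is surjective, and its
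kernel projects isomorphically to the factor $i=0$.  Hence the composite of
the edge homomorphism $H_c^b(GL_n^\circ) \to E_1^{0,b}$ with the projection
to that factor is a pro-isomorphism.  This composite is the restriction to
$GL_n(\bZ_p)$.
\end{proof}

The stable cohomology of $GL_n(\bZ_p)$ is known, in view of the following
results.

\begin{proposition}[\cite{vdK80}, \cite{Pan86}, \cite{HM97}, \cite{BM95}]
\label{prop:K}
\leavevmode
\begin{enumerate}
\item
For each~$b$ there is an integer $N$ such that the restriction
$H^b(GL(R)) \to H^b(GL_n(R))$ is an isomorphism for all $n \ge N$ and all
commutative local rings~$R$.
\item
For $i\ge1$ the group $\pi_i K(\bZ_p)^\wedge_p$ is a finitely generated
$\bZ_p$-module, and is the limit over~$m$ of the finite groups
$K_i(\bZ/p^m) \otimes \bZ_p$.
\item
For $p$ odd, $K(\bZ_p) \simeq j \vee \Sigma j \vee \Sigma^3 ku$ after
$p$-completion.
\end{enumerate}
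\end{proposition}

\begin{lemma} \label{lem:discrete}
The natural map $\lim_n H_c^b(GL_n(\bZ_p)) \to H^b(BGL(\bZ_p)^+)$ is an
isomorphism.
\end{lemma}

\begin{proof}
We have $H_c^b(GL_n(\bZ_p)) = \colim_m H^b(GL_n(\bZ/p^m))$.  By the uniform
bound in Proposition~\ref{prop:K}(1), this equals
$\colim_m H^b(BGL(\bZ/p^m)^+)$ for large~$n$.

If a finitely generated $\bZ_p$-module~$M$ is the limit of a tower of finite
$p$-groups~$M_m$, then that tower is pro-isomorphic to $\{M/p^m\}_m$, and
$$
\colim_m H^*(K(M_m, i)) \cong H^*(K(M, i))
$$
for each $i\ge1$.  The spaces $BGL(R)^+$ are simple, and their mod~$p$
cohomology is unchanged by $p$-completion.  Proposition~\ref{prop:K}(2) and
induction up the Postnikov towers, using the Serre spectral sequence, now
show that $\colim_m H^b(BGL(\bZ/p^m)^+) \cong H^b(BGL(\bZ_p)^+)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:localization} and Lemma~\ref{lem:discrete},
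restriction to the discrete group $GL(\bZ_p)$ induces an isomorphism
$$
\lim_n H_c^s(GL_n^\circ; \Lambda) \longto H^s(BGL(\bZ_p)^+; \Lambda)
$$
for $\Lambda = \bF_p$ and all~$s$.  By Proposition~\ref{prop:stability} the
tower on the left is constant for $n>s$, for every~$\Lambda$.  The five lemma
therefore extends the isomorphism to all~$\Lambda$.  Combining this with
Theorem~\ref{thm:compare}, we get
$$
H_c^s(\bS_n; \Lambda) \cong H_c^s(GL_n^\circ; \Lambda)
	\cong H^s(BGL(\bZ_p)^+; \Lambda)
$$
for $s<n$.  The second isomorphism is induced by group homomorphisms, so it
respects products and cohomology operations.  For $p$ odd,
Proposition~\ref{prop:K}(3) shows that $BGL(\bZ_p)^+$ and
$J \times BJ \times SU$ have equivalent $p$-completions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E2}]
The groups in Theorem~\ref{thm:main} are finite, so passage to the limit
over~$\Lambda$ gives the isomorphism with $\bZ_p$-coefficients.

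Let $W = W(\bar\bF_p)$.  By \cite[Prop.~2.5.1]{BSSW24}, the inclusion
$W \to \pi_0 E_n$ has a continuous, additive and $\bG_n$-equivariant
retraction.  Hence $H_c^s(\bG_n; W)$ is a direct summand of~$E_2^{s,0}$.  By
Galois descent,
$$
H_c^s(\bG_n; W) \otimes_{\bZ_p} W \cong
	H_c^s(\bS_n; \bZ_p) \otimes_{\bZ_p} W \,.
$$
It follows that the finitely generated $\bZ_p$-modules $H_c^s(\bG_n; W)$ and
$H_c^s(\bS_n; \bZ_p)$ are isomorphic.

For the last claim, let $p$ be odd and choose the topological generator~$r$
of $\bZ_p^\times$ to be a prime number.  By Quillen~\cite{Qui72}, the space
$J$ is the $p$-completion of $BGL(\bF_r)^+$, and $H^{2k}(J; \bZ_p)$ is finite
for $k>0$.  The $k$-th Chern class of the Brauer lift restricts on the cyclic
subgroup $\bF_{r^k}^\times \subset GL_k(\bF_r)$ to
$u \cdot ru \cdots r^{k-1} u$, where $u$ generates
$H^2(\bF_{r^k}^\times; \bZ)$.  This product has order $r^k-1$.  For
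$k = i(p-1)$ we have $2k = iq$ and $\ord_p(r^k-1) = 1 + \ord_p(i)$.  Hence
$H^{iq}(J; \bZ_p)$ contains an element of order $p^{1+\ord_p(i)}$.  Since $J$
is a retract of $J \times BJ \times SU$, so does $H_c^{iq}(\bS_n; \bZ_p)$ for
$iq<n$.
\end{proof}

\end{document}
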